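\documentclass[11pt]{amsart}

\usepackage{mathrsfs,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\numberwithin{equation}{section}

\def\mZ{\mathbb Z}  \def\mQ{\mathbb Q}  \def\mF{\mathbb F}
\def\cA{\mathscr A} \def\cP{\mathscr P} \def\cS{\mathscr S}
\def\cN{\mathscr N} \def\cM{\mathscr M}
\def\Ga{\varGamma}  \def\De{\varDelta}  \def\La{\varLambda}
\def\Hom{\operatorname{Hom}}
\def\Wh{\operatorname{Wh}}

\title{On $K_0$ of the unstable homotopy category of polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Grothendieck group of all finite connected CW-complexes, taken up to homotopy equivalence and added by the wedge, is free abelian, and we give a basis. Thus Freyd's theorem holds unstably and for arbitrary fundamental groups. The reason is that, up to summands which are simply connected co-H-spaces, every such complex is a wedge of primes in exactly one way. The method also yields a Kneser--Milnor theorem in all dimensions $n\ge4$: closed oriented smooth $n$-manifolds factor uniquely under connected sum, up to simply connected summands.
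\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The subject of this paper is the Grothendieck group $K_0(\cP)$ of the monoid $\cP$ of homotopy types of polyhedra (finite connected CW-complexes) under the wedge. Its stable counterpart is free by a theorem of Freyd \cite{fr}, which Drozd \cite{dr} has derived from a theory of genera in hom-finite additive categories. The unstable group goes back to Hilton \cite{hi}. Here the category is not additive, and the fundamental groups bring in arbitrary group rings, so both hypotheses of \cite{dr} fail. The closest uniqueness theorems that we know are that of Wilkerson \cite{wi} and its extensions by Gray \cite{gr} and by Huang and Wu \cite{hw}. For wedges, they concern simply connected co-H-spaces localized or completed at a prime. We show that Freyd's theorem nevertheless holds with no restriction at all: \emph{the group $K_0(\cP)$ is free abelian} (Theorem~\ref{main}). This rests on a unique factorization theorem: \emph{up to summands which are simply connected co-H-spaces, every polyhedron is a wedge of primes in exactly one way} (Theorem~\ref{ufd}). These primes, together with spheres and primary co-H-spaces, form a basis. In particular, whenever $X\vee Z\simeq Y\vee Z$, one can replace $Z$ by a simply connected co-H-space (Corollary~\ref{cancel}). Unlike in the stable case, spheres do not suffice (Example~\ref{klein}).

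There are two main tools. The first is an additive category $\cN$ of simply connected spaces, built from the cocyclic maps of Varadarajan \cite{va}. In it any two wedge decompositions commute modulo the ideal of cocyclic maps (Lemma~\ref{commute}), much as two direct decompositions of a group agree modulo the centre in the classical Krull--Remak--Schmidt theory. We lift idempotents modulo this ideal by adding spheres, a device which in the stable setting is due to Freyd. It follows that simply connected primes have an exchange property, in the sense of Crawley and J\'onsson \cite{cj}, among all polyhedra (Theorem~\ref{exch}). The theory of \cite{dr} enters through the subcategory of co-H-spaces. The second tool deals with the fundamental group. As in the topological proof of the Kurosh theorem, we compare two decompositions in a covering space. We then cut this infinite covering down to a finite complex without losing the splitting found there (Lemma~\ref{key}). This gives unique factorization modulo simply connected summands (Theorem~\ref{grushko}).

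As an application of the second tool, we prove that \emph{closed oriented smooth $n$-manifolds factor uniquely under connected sum modulo simply connected manifolds}, for every $n\ge4$ (Theorem~\ref{km}). For $n=3$ this is the Kneser--Milnor theorem \cite{mi}. Without stabilization, uniqueness fails in every dimension $n\ge4$ \cite{bc}. For $n=4$ a stable prime decomposition is due to Kreck, L\"uck and Teichner \cite{klt}. It comes with a stable form of Kneser's conjecture, which is false for $n\ge5$ (Example~\ref{kneser}).

\section{Generalities}
\label{general}

A \emph{polyhedron} is a pointed space with the homotopy type of a finite connected CW-complex. We denote by $\cP$ the monoid of homotopy types of polyhedra under $\vee$, by $\cS$ the submonoid of simply connected ones, and by $\cA\subset\cS$ the submonoid of simply connected co-H-spaces. We write $kX$ for the sum of $k$ copies of $X$. A \emph{bouquet} is a finite wedge of spheres of dimensions at least $2$. The Grothendieck group $K_0$ of a commutative monoid is its group completion, and $[X]$ is the class of $X$ in it.

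\begin{defin}\label{prime}
Let $M$ be a commutative monoid and $M'$ a submonoid that contains all summands of its elements. We call $X,Y\in M$ \emph{equivalent modulo $M'$} if $X+J=Y+L$ for some $J,L\in M'$. The equivalence classes form a monoid $M/M'$. An element $X\notin M'$ is \emph{prime modulo $M'$} if, whenever $X$ is equivalent to $Y+Z$, one of $Y,Z$ lies in $M'$. We say that $M$ has \emph{unique factorization modulo $M'$} if $M/M'$ is the free commutative monoid on the classes of primes.
\end{defin}

In the rest of this section all spaces are simply connected CW-complexes, not necessarily finite. Let $HX$ be the reduced integral homology of $X$, as a graded group, so that $H(X\vee Y)=HX\oplus HY$. A homomorphism $HX\to HY$ is \emph{geometric} if it is induced by a map. By Whitehead's theorem, a map inducing an isomorphism is an equivalence. A space with finitely generated $HX$ is a polyhedron. The \emph{projector} of a decomposition $X\simeq X'\vee X''$ is the projection of $HX$ onto $HX'$ along $HX''$.

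\begin{defin}
A homomorphism $u:HX\to HY$ is \emph{cocyclic} if $(1,u):HX\to H(X\vee Y)$ is geometric. The set of such homomorphisms is denoted by $I(X,Y)$. A geometric homomorphism $f:HX\to HY$ is \emph{normal} if $I(Y,Z)f\subseteq I(X,Z)$ for all $Z$. We denote by $\cN(X,Y)$ the subgroup of $\Hom(HX,HY)$ generated by the normal homomorphisms.
\end{defin}

\begin{lem}\label{basic}
\begin{enumerate}
\item $I(X,Y)$ is a subgroup of $\Hom(HX,HY)$.
\item If $u\in I(X,Y)$, and $f:HX\to HY$ and $g:HY\to HZ$ are geometric, then $f+u$ is geometric and $gu\in I(X,Z)$.
\item $X$ is a co-H-space if and only if $1\in I(X,X)$.
\item The groups $\cN(X,Y)$ form an additive category $\cN$ with direct sum $\vee$. It contains the isomorphisms induced by equivalences, and $I$ is an ideal in it.
\end{enumerate}
\end{lem}
\begin{proof}
For $u\in I(X,Y)$ let $\mu_u:X\to X\vee Y$ induce $(1,u)$.

(1) The map $(\mu_v\vee1)\mu_u$, followed by the folding of the two copies of $Y$, induces $(1,u+v)$. The self-map of $X\vee Y$ that is $\mu_u$ on $X$ and the inclusion on $Y$ is an equivalence. The restriction of its inverse to $X$ induces $(1,-u)$.

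(2) Compose $\mu_u$ with maps inducing $(f\ \,1):HX\oplus HY\to HY$ and $1\oplus g$, respectively.

(3) A comultiplication induces $(1,1)$. Conversely, both projections of a map $\mu$ inducing $(1,1)$ are equivalences. If $a,b$ are their inverses, $(a\vee b)\mu$ is a comultiplication.

(4) Composites of normal homomorphisms are normal. By (2), cocyclic homomorphisms are geometric and normal. An equivalence $f$ is normal, as the map $(f^{-1}\vee1)\mu_uf$ shows. The projection $X\vee L\to X$ is normal, as $\mu_u\vee1_L$ shows. The inclusion $X\to X\vee L$ is normal: restrict a map $X\vee L\to X\vee L\vee Z$ to $X$ and then collapse $L$. Finally, $I$ is stable under composition with morphisms of $\cN$ on the left by (1) and (2), and on the right by (1) and the definition of normality.
\end{proof}

We write $x\equiv y$ if $x-y\in I$. By (3), the co-H-spaces are exactly the zero objects of $\cN/I$, so this class is closed under finite wedges and wedge summands. If $X$ or $Y$ is a co-H-space, then $\cN(X,Y)=I(X,Y)$. If $X$ is one, this group consists of all geometric homomorphisms.

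\begin{lem}\label{commute}
If $e$ and $f$ are the projectors of two decompositions $W\simeq U\vee U'\simeq V\vee V'$, then $ef\equiv fe$.
\end{lem}
\begin{proof}
Consider the self-map of $W$ that is the inclusion on $U$ and the composite $U'\to W\to V\to W$ on $U'$. It induces $e+f(1-e)$. Its restriction to $V$ is a map $V\to V\vee V'$ inducing $(1,(1-f)e)$. Hence $(1-f)ef\equiv0$. Interchanging $V$ and $V'$ gives $fe(1-f)\equiv0$. The difference of these two elements is $ef-fe$.
\end{proof}

We call $u\in\cN(X,X)$ a \emph{quasi-idempotent} if $u^2\equiv u$ and the homomorphism $(u,1-u):HX\to H(X\vee X)$ is geometric. By Lemma~\ref{basic}\,(2), everything congruent to a quasi-idempotent is a quasi-idempotent.

\begin{lem}\label{split}
A quasi-idempotent $u$ with $u^2=u$ is the projector of a decomposition of $X$.
\end{lem}
\begin{proof}
Both $u$ and $1-u$ are induced by self-maps of $X$. Their mapping telescopes $X'$ and $X''$ have homology $uHX$ and $(1-u)HX$. So the composite $X\to X\vee X\to X'\vee X''$, where the first map induces $(u,1-u)$, is an equivalence with projector $u$.
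\end{proof}

\begin{lem}\label{factor}
Let $X\in\cS$ and $u\in I(X,Y)$. Then $u=hk$, where $k\in I(X,T)$, $h\in I(T,Y)$ and $T$ is the suspension of a polyhedron.
\end{lem}
\begin{proof}
Let $\mu:X\to X\vee Y$ induce $(1,u)$. Choose simplicial models, with $X$ finite and with the summands of the target joined by an edge, and make $\mu$ simplicial. Regard the midpoint of this edge as the wedge point. The preimages of the two summands are compact subpolyhedra $X_+$ and $X_-$ of $X$. If $X_0=X_+\cap X_-$ is empty, then $u=0$. Otherwise $\mu$ is a composite
\[
X\longrightarrow X/X_0=X/X_-\vee X/X_+\xrightarrow{\ a\vee b\ }X\vee Y .
\]
The map $X\to X/X_-\xrightarrow aX$ is an equivalence and is constant on $X_-$. So the inclusion $X_-\to X$ is null-homotopic, and hence so is $X_-\to X/X_+=X_-/X_0$. By the Puppe sequence, $b$ factors through $\Sigma X_0$. This space is equivalent to a wedge of circles and of the suspension $T$ of a polyhedron. As $Y$ is simply connected, $b$ factors as $X/X_+\xrightarrow cT\to Y$. Replacing $a\vee b$ by $a\vee c$, we get a map $X\to X\vee T$ inducing $(1,k)$, and $u=hk$, where $h$ is induced by $T\to Y$.
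\end{proof}

\section{Co-H-spaces and exchange}
\label{coh}

We now regard $\cA$ also as a full subcategory of $\cN$. Its morphisms are all geometric homomorphisms, so two objects are isomorphic exactly when they are homotopy equivalent. Thus $K_0(\cA)$ means the same for the monoid and for the category.

\begin{prop}\label{max}
The category $\cA$ is additive, its idempotents split, and its groups of morphisms are finitely generated. Every $C\in\cA$ is isomorphic in $\mQ\otimes\cA$ to a bouquet. In particular, a non-zero multiple of $1_C$ factors through a bouquet in $\cA$.
\end{prop}
\begin{proof}
The first sentence follows from Lemmas~\ref{basic} and \ref{split}. The category $\mQ\otimes\cA$ embeds faithfully into graded vector spaces, and the embedding is full on bouquets. By Lemma~\ref{factor}, $C$ is a summand of the suspension $T$ of a polyhedron, so it suffices to treat $T$. There is a rational equivalence $B\to T$ with $B$ a bouquet \cite[Theorem 24.5]{fht}. The rationalization $B_\mQ$ is a telescope of rational self-equivalences of $B$. As $T$ is compact, the map $T\to T_\mQ\simeq B_\mQ$ factors through a finite stage, which gives a rational equivalence $T\to B$. The composite $B\to T\to B$ is invertible in $\mQ\otimes\cA$, so $B$ is a summand of $T$ there. The complementary idempotent vanishes on rational homology, hence is zero.
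\end{proof}

Let $C_p$ be the image of $C$ in $\mZ_{(p)}\otimes\cA$. Objects $C,C'$ are \emph{of the same genus} if $C_p\simeq C'_p$ for all primes $p$. Let $B(C)$ be the bouquet with the same Betti numbers as $C$. We call $C$ \emph{$p$-primary} if $C_q\simeq B(C)_q$ for all $q\ne p$ but not for $q=p$.

By Proposition~\ref{max}, $\cA$ satisfies the Max-condition of \cite{dr}, with the spheres as S-objects. Their endomorphism rings are $\mZ$, so all class groups vanish. Therefore \cite[Corollary 1.6, Theorems 4.5 and 4.7]{dr} apply exactly as they do to the stable category in \cite[Example 4.10]{dr}, and give the following.

\begin{thm}[Drozd]\label{drozd}
Objects of $\cA$ of the same genus have the same class in $K_0(\cA)$. This group is free. A basis is formed by the spheres $S^n$, $n\ge2$, and by the indecomposable $p$-primary objects for all primes $p$, one from each genus.
\end{thm}

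Next we show that quasi-idempotents come from actual decompositions once spheres are added.

\begin{lem}\label{lift}
Let $u$ be a quasi-idempotent of $X\in\cS$. There are a bouquet $B$ and a decomposition of $X\vee B$ whose projector is congruent to $u\oplus0$. Consequently, if $X$ is prime modulo $\cA$, then $u\equiv0$ or $u\equiv1$.
\end{lem}
\begin{proof}
Let $I_0\subseteq I$ be the ideal of morphisms of $\cN$ that factor through bouquets, and put $z=u-u^2$. By Lemma~\ref{factor} and Proposition~\ref{max}, a non-zero multiple of $z$ lies in $I_0$. So in the image $\La$ of $\mZ[u]$ modulo $I_0$ the ideal $z\La$ is finite, and some positive power $\omega$ of $z$ is idempotent in $\La$. In the ring $(1-\omega)\La$ the element $z$ is nilpotent, so $(1-\omega)u$ is congruent modulo $z\La$ to an idempotent. Thus, adding to $u$ an element of $z\mZ[u]$, we may suppose that $u-u^2\in I_0$.

The groups $I(X,S^n)\subseteq\Hom(H_nX,\mZ)$ are free of finite rank, and almost all are zero. Choose bases in them and assemble these into one morphism $v\in I(X,B)$, where $B$ is a bouquet. Every morphism of $\cN$ from $X$ to a bouquet $B'$ is then $cv$ for a unique $c\in\cN(B,B')$. In particular
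\[
vu=wv\quad\text{and}\quad u-u^2=hv
\]
for some $w\in\cN(B,B)$ and $h\in\cN(B,X)$. As $vhv=(w-w^2)v$, uniqueness gives $vh=w-w^2$. Therefore the endomorphism
\[
\varepsilon=\begin{pmatrix}u&h\\ v&1-w\end{pmatrix}\quad\text{of $X\vee B$ satisfies}\quad
\varepsilon^2-\varepsilon=\begin{pmatrix}0&uh-hw\\0&0\end{pmatrix}.
\]
The last matrix lies in $I$ and has square zero. So $3\varepsilon^2-2\varepsilon^3$ is an idempotent congruent to $\varepsilon$, hence to the quasi-idempotent $u\oplus0$. By Lemma~\ref{split}, it is the projector of a decomposition $X\vee B\simeq X'\vee X''$. If $X$ is prime, then $X'$ or $X''$ is a co-H-space, so this projector is congruent to $0$ or to $1$.
\end{proof}

From now on spaces need not be simply connected, and $\tilde Y$ is the universal covering of $Y$. If $G=\pi_1Y$ and $T$ is simply connected, the reduced homology of the universal covering of $Y\vee T$ is $H\tilde Y\oplus(\mZ G\otimes HT)$. A map is an equivalence if it induces isomorphisms of fundamental groups and of the homology of universal coverings.

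\begin{thm}[Exchange theorem]\label{exch}
Let $J\in\cS$ be prime modulo $\cA$, and let $U,V_1,V_2$ be any polyhedra with $U\vee J\simeq V_1\vee V_2$. After interchanging $V_1$ and $V_2$ if necessary, there are $T\in\cA$ and a polyhedron $V'$ such that
\[
V_1\vee T\simeq V'\vee J\quad\text{and}\quad U\vee T\simeq V'\vee V_2 .
\]
\end{thm}
\begin{proof}
Put $W=V_1\vee V_2$ and $G=\pi_1W$, and identify $U\vee J$ with $W$ by the given equivalence. The lift of $J$ at the base point is a wedge summand of $\tilde W$. Let $\iota:HJ\to H\tilde W$ and $\pi:H\tilde W\to HJ$ be the inclusion and the projection, and let $e=\iota\pi$. On the other hand, $\tilde W$ is a tree-like union of copies of $\tilde V_1$ and $\tilde V_2$, and so is equivalent to their wedge. Let $f_\lambda$ be the projectors onto these copies, and put $u_\lambda=\pi f_\lambda\iota$.

Each $(u_\lambda,1-u_\lambda)$ is geometric, because $(f_\lambda,1-f_\lambda)$ is. By Lemma~\ref{commute}, $u_\lambda^2=\pi f_\lambda ef_\lambda\iota\equiv u_\lambda$. So the $u_\lambda$ are quasi-idempotents of $J$. Almost all of them are zero, and their sum is $1\not\equiv0$. By Lemma~\ref{lift}, $u_\lambda\equiv1$ for some $\lambda$. Write $f=f_\lambda$, and suppose that it belongs to a copy of $\tilde V_1$. Dragging the base point around a loop changes the lift of our equivalence by a covering transformation, so we may suppose that this copy contains the base point. Now
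\[
f\iota=fe\iota\equiv ef\iota=\iota u_\lambda\equiv\iota .
\]
By Lemma~\ref{factor}, $\iota-f\iota=hk$ with $T\in\cA$, $k\in I(J,T)$ and $h\in I(T,\tilde W)$.

Since $k$ is cocyclic, $(f\iota,k)$ is induced by a map $J\to\tilde V_1\vee T$. Let $j:J\to V_1\vee T$ be its projection. Since $T$ is a co-H-space, $(-h,1)$ is induced by a map $T\to\tilde W\vee T$. Let $t:T\to W\vee T$ be its projection. Define
\[
\varphi:U\vee T\vee J\longrightarrow W\vee T
\]
to be the inclusion on $U$, the map $t$ on $T$, and the map $j$ on $J$. It is an isomorphism on fundamental groups. On $H\tilde W\oplus(\mZ G\otimes HT)$ it induces
\[
\begin{pmatrix}1&-\hat h\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ \hat k&1\end{pmatrix},
\]
where $\hat h$ is the $\mZ G$-linear extension of $h$, and $\hat k$ is zero on $H\tilde U$ and is $1\otimes k$ on $\mZ G\otimes HJ$. Hence $\varphi$ is an equivalence.

Let $V'$ be the mapping cone of $j$. Passing to the cones on $J$, we see that $\varphi$ induces an equivalence $\bar\varphi:U\vee T\to V'\vee V_2$. It remains to show that the composite
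\[
\psi:V_1\vee T\subseteq W\vee T\xrightarrow{\varphi^{-1}}U\vee T\vee J\xrightarrow{\bar\varphi\vee1}V'\vee V_2\vee J\longrightarrow V'\vee J
\]
is an equivalence. By construction, $\psi j$ is homotopic to the inclusion of $J$, and the projection of $\psi$ to $V'$ is homotopic to the canonical map into the cone. So $\psi$ is an isomorphism on fundamental groups. It also follows that the homology sequence of universal coverings for $J\to V_1\vee T\to V'$ is short exact, and that $\psi$ maps it to the split sequence for $J\to V'\vee J\to V'$ by the identity at both ends. The five lemma finishes the proof.
\end{proof}

\section{Factorization modulo simply connected summands}
\label{fund}

In this section ``prime'' means prime modulo $\cS$, and $\approx$ denotes equivalence modulo $\cS$. For a finite family $R$ of elements of $\pi_1X$, let $X[R]$ be obtained from $X$ by attaching a $2$-cell along each of them.

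\begin{lem}\label{kill}
\begin{enumerate}
\item If $R$ and $R'$ have the same normal closure, then $X[R]\vee|R'|S^2\simeq X[R']\vee|R|S^2$.
\item Let $t_1,\dots,t_s$ be the classes of the circles in $Y\vee sS^1$, and let $b_1,\dots,b_s\in\pi_1Y$. Then $(Y\vee sS^1)[t_1b_1,\dots,t_sb_s]\simeq Y$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), both sides are obtained by attaching cells along $R$ and $R'$ together. In (2), each new cell collapses through its own circle.
\end{proof}

The next lemma is the key step of this section.

\begin{lem}\label{key}
Let an equivalence $X\vee X'\simeq Y_1\vee\dots\vee Y_l\vee sS^1$ of polyhedra be given, and use it to identify their fundamental groups. Suppose that $A=\pi_1X$ is non-trivial and is not conjugate to a subgroup of any $B_j=\pi_1Y_j$. Then there is $J\in\cS$ such that $X\vee J$ is equivalent either to $Z\vee S^1$ for some $Z\in\cP$, or to $Z_1\vee Z_2$ with $Z_1,Z_2\in\cP\setminus\cS$.
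\end{lem}
\begin{proof}
\emph{Step 1: a common model.} Take finite simplicial complexes for all the summands. Let $W$ consist of $X$ and $X'$ joined by an edge. Let $W'$ consist of a central vertex, $s$ loops at it, and an edge from it to each $Y_j$. By Stallings \cite{st}, the Whitehead group of $\pi_1W'$ is $\bigoplus_j\Wh(B_j)$. Every element of $\Wh(B_j)$ is the torsion of an equivalence from $Y_j$ to a finite complex \cite[\S\,22]{co2}. So, changing the $Y_j$ within their homotopy types, we may suppose that the given equivalence $\varphi:W\to W'$ is simple. Then there is a compact polyhedron $E$ that collapses onto both $W$ and $W'$, compatibly with $\varphi$. The collapses give PL maps $\alpha:E\to W$ and $\beta:E\to W'$ with contractible point inverses and with $\beta\simeq\varphi\alpha$. Such maps are equivalences over every subpolyhedron of the target (see \cite{co1} for both facts).

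By a \emph{wall} we mean a compact contractible subpolyhedron with a bicollar. Over the interior of an edge a simplicial map is a product projection. So the preimage under $\alpha$ of a generic point of the joining edge of $W$ is a wall $\Ga$. It separates $E$, and one of its closed sides, $X^\circ$, is equivalent to $X$. Likewise, the preimages under $\beta$ of generic points on the $l$ edges and $s$ loops of $W'$ are disjoint walls $\De_i$. They cut $E$ into pieces equivalent to the $Y_j$ and one contractible piece.

\emph{Step 2: an essential wall.} Let $\hat E$ be the covering of $E$ with fundamental group $A$. It contains a copy of $X^\circ$, and
\[
\hat E=X^\circ\cup_\Ga N ,
\]
where $N$ is connected. Since $\pi_1\hat E=A*\pi_1N$ is generated by $A$, the space $N$ is simply connected.

Call a wall \emph{essential} if it does not separate, or if neither of its sides is simply connected. The lifts of the $\De_i$ are walls in $\hat E$. They cut it into pieces whose fundamental groups are trivial or conjugate to subgroups of the $B_j$. If all these walls separate, then $A$ is the free product of the groups of the pieces, by van Kampen's theorem. By our hypothesis at least two of these groups are then non-trivial, and a wall between the two pieces is essential. So in any case $\hat E$ contains an essential wall $\De$. It meets $X^\circ$: otherwise, as $X^\circ$ carries $\pi_1\hat E$, it would separate and have a simply connected side.

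\emph{Step 3: a finite quotient.} Let $K$ be a compact regular neighbourhood of $X^\circ\cup\De$ in $\hat E$. The closure of $\hat E\setminus K$ has finitely many components, and they lie in $N$. Collapse each of them to a separate point. The result is a finite complex
\[
\bar E=X^\circ\cup_\Ga\bar N .
\]
Collapsing connected subcomplexes is surjective on fundamental groups. So $\bar N$ is simply connected, and $\pi_1\hat E\to\pi_1\bar E$ is an isomorphism.

The wall $\De$ is still essential in $\bar E$. Indeed, the collapsed sets are connected and miss $\De$, so $\De$ separates $\bar E$ if and only if it separates $\hat E$. If it does, the group of each side in $\hat E$ is a non-trivial free factor of $\pi_1\hat E$. It therefore has non-trivial image in the group of the corresponding side in $\bar E$.

As $\Ga$ is contractible, $\bar E\simeq X\vee J$ with $J=\bar N\in\cS$. As $\De$ is contractible, we can shrink its bicollar to an edge without changing the homotopy type. This gives $\bar E\simeq Z\vee S^1$ if $\De$ does not separate, and $\bar E\simeq Z_1\vee Z_2$ with $Z_1,Z_2\notin\cS$ if it does.
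\end{proof}

\begin{thm}\label{grushko}
The monoid $\cP$ has unique factorization modulo $\cS$.
\end{thm}
\begin{proof}
The least number of generators of $\pi_1X$ is invariant under $\approx$, is additive by Grushko's theorem, and vanishes only on $\cS$. So every polyhedron is equivalent to a wedge of primes, and $S^1$ is prime. To prove uniqueness, let
\[
W\simeq X_1\vee\dots\vee X_k\vee rS^1\vee J\simeq Y_1\vee\dots\vee Y_l\vee sS^1\vee L ,
\]
where $J,L\in\cS$, and the $X_i,Y_j$ are primes not equivalent to $S^1$. Let $A_i$ and $B_j$ be their fundamental groups. Then
\[
G=\pi_1W=A_1*\dots*A_k*F=B_1*\dots*B_l*F' ,
\]
where $F$ and $F'$ are free of ranks $r$ and $s$.

Neither conclusion of Lemma~\ref{key} can hold for $X_i$. So $A_i$ is conjugate to a subgroup of some $B_j$. In the same way, this $B_j$ is conjugate to a subgroup of some $A_{i'}$. In a free product, $A_i\cap gA_{i'}g^{-1}\ne1$ implies $i=i'$ and $g\in A_i$. Hence $A_i$ and $B_j$ are conjugate. By symmetry, $k=l$, and we can renumber so that $A_i$ is conjugate to $B_i$ for all $i$. Factoring out the normal closure of all these groups gives $r=s$.

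Fix $i$, and let $N_i$ be the normal closure of $F$ and of the $A_j$ with $j\ne i$. Let $R$ consist of generators of these groups. The first decomposition shows that $W[R]\approx X_i$. The group $B_i$ maps isomorphically onto $G/N_i$, and $B_j\subseteq N_i$ for $j\ne i$. So for each circle $t_m$ of the second decomposition there is $b_m\in B_i$ with $t_mb_m\in N_i$. Let $R'$ consist of the elements $t_mb_m$ and of generators of the $B_j$ with $j\ne i$. The quotient of $G$ by the normal closure of $R'$ is generated by $B_i$, so this normal closure is $N_i$. By Lemma~\ref{kill},
\[
X_i\approx W[R]\approx W[R']\approx Y_i . \qedhere
\]
\end{proof}

\subsection{The case of manifolds}

Let $n\ge4$. We denote by $\cM_n$ the monoid of closed connected oriented smooth $n$-manifolds under connected sum, up to orientation-preserving diffeomorphism.

\begin{thm}\label{km}
The monoid $\cM_n$ has unique factorization modulo the submonoid of simply connected manifolds. In particular, if $X\#Z\cong Y\#Z$, or if $kX\cong kY$ for some $k\ge1$, then $X\#J\cong Y\#L$ for some simply connected $J,L\in\cM_n$.
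\end{thm}
\begin{proof}
Replace $\vee$ by $\#$, equivalences by diffeomorphisms, and $S^1$ by $O=S^1\times S^{n-1}$. The proof of Theorem~\ref{grushko} carries over word for word once we have the analogues of the two lemmas.

\emph{The analogue of Lemma~\ref{kill}.} Let $X[R]$ be obtained by surgeries on disjoint framed circles representing the elements of $R$. Suppose that $R'$ has the same normal closure. The circles of $R'$ are null-homotopic in $X[R]$. As $n\ge4$, they are isotopic to an unlink in a ball, and surgery on them adds summands that are $S^{n-2}$-bundles over $S^2$. Performing both families of surgeries, we see that $X[R]$ and $X[R']$ are equivalent modulo simply connected manifolds, for all choices of circles and framings. This is all that was used from part (1). For part (2), note that $Y\#sO$ is the upper boundary of $Y\times[0,1]$ with $s$ $1$-handles attached. Represent $t_mb_m$ by a circle that crosses the belt sphere of the $m$-th handle once and misses the other belt spheres. The $2$-handles attached along these circles cancel the $1$-handles, so the surgeries give $Y$.

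\emph{The analogue of Lemma~\ref{key}.} A wall is now an embedded two-sided standard sphere $S^{n-1}$. Step 1 is not needed. We take for $E$ the manifold $X\#X'$, for $X^\circ$ the punctured manifold $X$, for $\Ga$ its boundary, and for the $\De_i$ the spheres that define the second decomposition. Step 2 is unchanged. In Step 3 we make $\De$ transverse to $\Ga$. We take for $K$ the union of $X^\circ$, a collar of $\Ga$ in $N$ and a tubular neighbourhood of $\De$, with corners rounded. It is connected. Every component $P$ of $\partial K$ lies in the simply connected manifold $N$, so it separates. Thus $P$ is the whole boundary of a component $D$ of the closure of $\hat E\setminus K$.

We claim that $P$ bounds a compact oriented manifold. Indeed, $P=P'\cup P''$, where $P'$ and $P''$ meet along their common boundary, $P'$ is a compact submanifold of codimension $0$ in a parallel copy of $\Ga$, and $P''$ is such a submanifold in two parallel copies of $\De$. The tangent bundle of $\hat E$ is trivial near each of these spheres. So the stable tangent bundle of $P$ is trivial near $P'$ and near $P''$. Therefore every product of two Stiefel--Whitney classes, or of two Pontryagin classes, of positive degrees vanishes on $P$. The only characteristic numbers left are $w_{n-1}[P]$ and, when $n-1=4m$, the number $p_m[P]$. The first is the Euler characteristic modulo $2$. It vanishes if $n-1$ is odd, and equals the square of the middle Wu class, hence vanishes again, if $n-1$ is even. By the signature theorem, $p_m[P]$ is a multiple of the signature of $P$, since the coefficient of $p_m$ in the $L$-polynomial is non-zero. This signature is zero by Novikov additivity, because submanifolds of codimension $0$ in a sphere have zero intersection form. An oriented manifold whose Stiefel--Whitney and Pontryagin numbers all vanish is an oriented boundary \cite{wa}, which proves the claim.

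So there is a compact connected oriented $Q$ with $\partial Q=\partial D$. By surgeries in its interior we make $Q$ simply connected. Instead of collapsing each $D$ to a point, replace it by the corresponding $Q$. As $P$ is connected, this has the same effect on fundamental groups and on the separation by $\De$. We obtain a closed oriented manifold $\bar E=X^\circ\cup_\Ga\bar N$ with $\bar N$ simply connected, in which the sphere $\De$ is essential. Hence $\bar E=X\#J$ with $J$ simply connected. Cutting along $\De$ and capping with discs shows that $\bar E$ is $Z\#O$, or is a connected sum of two manifolds that are not simply connected.
\end{proof}

\section{$K_0$ of polyhedra}
\label{k0}

We now combine the exchange theorem with Theorem~\ref{grushko}. In this section ``prime'' means prime modulo $\cA$, unless stated otherwise.

\begin{thm}\label{ufd}
The monoid $\cP$ has unique factorization modulo $\cA$.
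\end{thm}
\begin{proof}
\emph{Existence.} For $X\in\cS$ let $\ell(X)$ be the rank of the finitely generated group $\cN(X,X)/I(X,X)$ plus the length of its torsion subgroup. This group is the endomorphism group of $X$ in $\cN/I$, and the zero objects there are the co-H-spaces. So $\ell$ is invariant under equivalence modulo $\cA$, it vanishes only on $\cA$, and $\ell(X\vee Y)\ge\ell(X)+\ell(Y)$. For any $X\in\cP$ choose a finite family $R$ generating $\pi_1X$, and add to $\ell(X[R])$ the least number of generators of $\pi_1X$. By Lemma~\ref{kill}\,(1) and Grushko's theorem, this is a well-defined function on $\cP$ with the same three properties. Induction on it shows that every element of $\cP/\cA$ is a sum of primes.

\emph{Uniqueness.} We work in $\cP/\cA$ and write it additively. Theorem~\ref{exch} and induction on $m$ give the following statement.
\begin{enumerate}
\item[(a)] If $J$ is a simply connected prime and $U+J=V_1+\dots+V_m$, then for some $i$ we have $V_i=V'+J$ and $U=V'+\sum_{j\ne i}V_j$.
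\end{enumerate}
Every simply connected element is a sum of simply connected primes. So repeated use of (a) gives a second statement.
\begin{enumerate}
\item[(b)] If $J$ is simply connected and $U+J=V_1+\dots+V_m$, then $V_i=V_i'+J_i$ for all $i$, where the $J_i$ are simply connected and $U=\sum_iV_i'$.
\end{enumerate}

Let $X$ be a prime that is not simply connected. Then $X$ is prime modulo $\cS$. Indeed, if $X+J=Y+Z+L$ with $J,L$ simply connected, then (b) gives $X=Y'+Z'+L'$. So $Y'=0$ or $Z'=0$, that is, $Y$ or $Z$ is simply connected. Moreover, let $Y$ be another such prime, with $X+J=Y+L$. Then (b) gives $X=Y'+L'$ and $Y=Y'+J_1$. Here $Y'$ is not simply connected, so $L'=J_1=0$ and $X=Y$.

Now suppose that two sums of primes are equal. By (a), a simply connected prime occurring in one of them occurs in the other and can be cancelled. So we may suppose that none of the primes is simply connected. Then they are primes modulo $\cS$. By Theorem~\ref{grushko}, they can be matched in pairs equivalent modulo $\cS$, and we have just seen that the members of each pair are equal in $\cP/\cA$.
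\end{proof}

\begin{thm}\label{main}
The group $K_0(\cP)$ is free abelian. A basis is formed by the classes of the following polyhedra:
\begin{enumerate}
\item the spheres $S^n$ with $n\ge2$;
\item the indecomposable $p$-primary simply connected co-H-spaces, for all prime numbers $p$, one from each genus;
\item the primes modulo $\cA$, one from each equivalence class modulo $\cA$.
\end{enumerate}
\end{thm}

The circle belongs to the third family. The first two families generate a subgroup isomorphic to $K_0(\cA)$.

\begin{proof}
The cokernel of $K_0(\cA)\to K_0(\cP)$ is $K_0(\cP/\cA)$. By Theorem~\ref{ufd}, it is free on the family (3). In view of Theorem~\ref{drozd}, it remains to show that $K_0(\cA)\to K_0(\cP)$ is injective.

Let $C,C'\in\cA$ and $C\vee Z\simeq C'\vee Z$ for some $Z\in\cP$. Attaching $2$-cells along corresponding families of generators gives $C\vee Z[R]\simeq C'\vee Z[R']$, where $R$ and $R'$ generate $\pi_1Z$ and $|R|=|R'|$. By Lemma~\ref{kill}\,(1), $Z[R]$ and $Z[R']$ become equivalent after adding $|R|S^2$. So we may suppose that $Z\in\cS$. Then $C\oplus Z\simeq C'\oplus Z$ in the additive category $\cN$. The ring $\mZ_{(p)}\otimes\cN(Z,Z)$ is finitely generated as a $\mZ_{(p)}$-module, hence semilocal. An object with a semilocal endomorphism ring cancels from direct sums (see \cite{ev}, and also \cite[\S\,3]{dr}). Therefore $C_p\simeq C'_p$ for all $p$, and $[C]=[C']$ in $K_0(\cA)$ by Theorem~\ref{drozd}.
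\end{proof}

\begin{cor}\label{cancel}
For polyhedra $X$ and $Y$ the following conditions are equivalent.
\begin{enumerate}
\item $kX\vee Z\simeq kY\vee Z$ for some $k\ge1$ and some polyhedron $Z$.
\item $X\vee C\simeq Y\vee C$ for some simply connected co-H-space $C\in\cA$.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (2) implies (1). If (1) holds, then $[X]=[Y]$, because $K_0(\cP)$ is torsion free. By Theorem~\ref{ufd}, $X\vee C_1\simeq Y\vee C_2$ with $C_1,C_2\in\cA$. Then $[C_1]=[C_2]$ in $K_0(\cP)$, hence in $K_0(\cA)$. So $C_1\vee C_3\simeq C_2\vee C_3$ for some $C_3\in\cA$, and we take $C=C_1\vee C_3$.
\end{proof}

\begin{exam}\label{klein}
In the stable category, two polyhedra with the same class become equivalent after adding a bouquet \cite[Example 4.10]{dr}. In Corollary~\ref{cancel} one cannot always take a bouquet for $C$. Let $K$ be the Klein bottle and $\La=\mF_2[\pi_1K]$. Since $\pi_1K$ is a non-abelian poly-(infinite cyclic) group, there is a non-free $\La$-module $P$ with $P\oplus\La\simeq\La^2$ \cite{sta}. Let $M$ be the Moore space with $HM=H_3M=\mZ/2$, and put $Y=K\vee M$. Let $X$ be the cone of a map $M\to K\vee2M$ which, on the homology of universal coverings, gives the split inclusion $\La\to\La^2$ with cokernel $P$. As $M$ is a co-H-space, the isomorphism $\La^2\simeq P\oplus\La$ is induced by a map $K\vee2M\to X\vee M$ that is the inclusion on $K$. Hence $X\vee M\simeq Y\vee M$. But for any bouquet $B$ the torsion in the homology of the universal covering is $P$ for $X\vee B$ and is $\La$ for $Y\vee B$. So these two polyhedra are not equivalent.
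\end{exam}

\begin{exam}\label{kneser}
The primes of Theorems~\ref{grushko} and \ref{km} cannot be read off from the Grushko decomposition of the fundamental group. Consider the polyhedron $(S^1\vee S^1)\times S^2$, or the manifold $\big((S^1\times S^2)\#(S^1\times S^2)\big)\times S^{n-3}$ with $n\ge5$. The fundamental group $G$ is free of rank $2$. The last factor gives a non-zero $G$-invariant homology class of the universal covering, of degree $2$ or $n-3$ respectively, and this class survives when simply connected summands are added. On the other hand, for a sum of two objects that are not simply connected, the homology of the universal covering in this degree is a direct sum of modules induced from subgroups of infinite index. Such a module has no non-zero invariants. So both examples are prime modulo simply connected summands, although their fundamental group is a non-trivial free product.
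\end{exam}

\begin{thebibliography}{99}

\bibitem{bc} I.~Bokor, D.~Crowley, S.~Friedl, F.~Hebestreit, D.~Kasprowski, M.~Land and J.~Nicholson, \emph{Connected sum decompositions of high-dimensional manifolds}, arXiv:1909.02628.

\bibitem{co1} M.~M.~Cohen, \emph{Simplicial structures and transverse cellularity}, Ann. of Math. 85 (1967), 218--245.

\bibitem{co2} M.~M.~Cohen, \emph{A Course in Simple-Homotopy Theory}, Springer, 1973.

\bibitem{cj} P.~Crawley and B.~J\'onsson, \emph{Refinements for infinite direct decompositions of algebraic systems}, Pacific J. Math. 14 (1964), 797--855.

\bibitem{dr} Yu.~A.~Drozd, \emph{On $K_0$ of locally finite categories}, J. Algebra 596 (2022), 289--310. Statements are numbered as in the arXiv version of May 2020.

\bibitem{ev} E.~G.~Evans, Jr., \emph{Krull--Schmidt and cancellation over local rings}, Pacific J. Math. 46 (1973), 115--121.

\bibitem{fht} Y.~F\'elix, S.~Halperin and J.-C.~Thomas, \emph{Rational Homotopy Theory}, Springer, 2001.

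\bibitem{fr} P.~Freyd, \emph{The Grothendieck group for stable homotopy is free}, Bull. Amer. Math. Soc. 73 (1967), 84--86.

\bibitem{gr} B.~Gray, \emph{On decompositions in homotopy theory}, Trans. Amer. Math. Soc. 358 (2006), 3305--3328.

\bibitem{hi} P.~Hilton, \emph{On the Grothendieck group of compact polyhedra}, Fund. Math. 61 (1967), 199--214.

\bibitem{hw} R.~Huang and J.~Wu, \emph{Cancellation and homotopy rigidity of classical functors}, arXiv:1706.02917.

\bibitem{klt} M.~Kreck, W.~L\"uck and P.~Teichner, \emph{Stable prime decompositions of four-manifolds}, in: Prospects in Topology, Ann. of Math. Stud. 138, Princeton Univ. Press, 1995, 251--269.

\bibitem{mi} J.~Milnor, \emph{A unique decomposition theorem for $3$-manifolds}, Amer. J. Math. 84 (1962), 1--7.

\bibitem{sta} J.~T.~Stafford, \emph{Stably free, projective right ideals}, Compositio Math. 54 (1985), 63--78.

\bibitem{st} J.~Stallings, \emph{Whitehead torsion of free products}, Ann. of Math. 82 (1965), 354--363.

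\bibitem{va} K.~Varadarajan, \emph{Generalised Gottlieb groups}, J. Indian Math. Soc. 33 (1969), 141--164.

\bibitem{wa} C.~T.~C.~Wall, \emph{Determination of the cobordism ring}, Ann. of Math. 72 (1960), 292--311.

\bibitem{wi} C.~Wilkerson, \emph{Genus and cancellation}, Topology 14 (1975), 29--36.

\end{thebibliography}

\end{document}
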